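\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\bmod}[1]{\,(\mathrm{mod}\ #1)}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\renewcommand{\v}{\mathbf{v}}
\renewcommand{\t}{\mathbf{t}}
\newcommand{\bxi}{\boldsymbol{\xi}}
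\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\hX}{\widehat{X}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[A cubic and a quadric in seventeen variables]{Intersections of cubic and quadric hypersurfaces in seventeen variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse principle and weak approximation for non-singular intersections of a cubic and a quadric hypersurface over $\QQ$, in at least $17$ variables.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C,Q\in\ZZ[x_1,\ldots,x_n]$ be a cubic and a quadratic form, and assume that the equations $C=Q=0$ define a complete intersection $X\subset\PP^{n-1}$. We ask how large $n$ has to be before local solubility forces $X$ to have a rational point.

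For diagonal forms there are results of Wooley \cite{wooley} for $n\geq13$. For a general non-singular $X$ the Hasse principle was proved by Browning, Dietmann and Heath-Brown \cite[Theorem 1.3]{BDH} when $n\geq29$. A preprint of Molla \cite{molla} treats $n\geq28$, and Arala, Bernert and Glas \cite{ABG} have recently reached $n\geq26$. This matches the range that Glas \cite{glas} had obtained for the asymptotic formula over $\FF_q(t)$. Our main result saves nine further variables.

\begin{theorem}\label{main}
Let $X$ be non-singular and let $n\geq17$. Then $X$ satisfies the Hasse principle and weak approximation.
\end{theorem}

Few of the local conditions need to be checked. By a result of Zahid \cite{zahid}, a cubic and a quadratic form in at least $14$ variables have a common non-trivial $p$-adic zero for every $p>293$. When $n\geq23$ the quadric contains a $9$-plane over each $\QQ_p$, and it follows as in \cite[\S1]{BDH} that $X(\QQ_p)\neq\emptyset$ for all $p$. In that range, therefore, $X$ has a rational point as soon as it has a real point.

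A conjecture of Colliot-Th\'el\`ene predicts that Theorem \ref{main} holds for all $n\geq6$ (see the appendix to \cite{PV}). We remain well short of this. At $n=16$ the principal error term in our argument is as large as the main term.

Theorem \ref{main} comes from an asymptotic formula. If $X$ is non-singular then $\rank(Q)\geq n-1$, and the cubic form defining $X$ may be chosen to be non-singular \cite[Corollary 3.2]{BDH}. Fix $m\geq1$ and $\x_0\in\ZZ^n$. Fix also a smooth compactly supported function $w:\RR^n\to\RR_{\geq0}$, on whose support $\nabla C$ and $\nabla Q$ are linearly independent. We put
\[
W(\x)=w(\x/P)\one_{\x\equiv\x_0\bmod m},\qquad
N(P)=\sum_{\substack{\x\in\ZZ^n\\ C(\x)=Q(\x)=0}}W(\x).
\]

\begin{theorem}\label{asymp}
Let $X$ and $C$ be non-singular and let $n\geq17$. Then there is a $\delta>0$ such that
\[
N(P)=\mathfrak{S}\mathfrak{I}P^{n-5}+O(P^{n-5-\delta}),
\]
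where $\mathfrak S$ and $\mathfrak I$ are the singular series and the singular integral. We have $\mathfrak I>0$ if $w$ is positive at some real zero of $C=Q=0$. We have $\mathfrak S>0$ if, for each prime $p$, there is a non-trivial zero in $\x_0+m\ZZ_p^n$.
\end{theorem}

Hyperplane sections lead to a result for singular $X$. The next theorem should be compared with the condition $n\geq30+\sigma$ indicated in \cite[\S1]{BDH}.

\begin{theorem}\label{sing}
Let $\sigma$ be the dimension of the singular locus of $X$, and let $n\geq18+\sigma$. Then the smooth locus of $X$ satisfies the Hasse principle and weak approximation.
\end{theorem}

\begin{notation}
We write $e(t)=e^{2\pi it}$ and $e_k(t)=e(t/k)$. The Ramanujan sum is $c_k(t)=\sum_{a\bmod k,\,(a,k)=1}e_k(at)$, and $\rad(k)$ is the product of the primes dividing $k$. The symbol $\EE$ denotes the mean value of a periodic function on $\ZZ^n$. The empty set has dimension $-1$. The value of the small positive number $\ve$ may change from line to line. Implied constants may depend on $C,Q,w,m$ and $\ve$. A prime is \emph{large} if it exceeds a suitable constant depending on $C$ and $Q$. Sections \ref{s:over}--\ref{s:major} are under the hypotheses of Theorem \ref{asymp}, with $P$ large.
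\end{notation}

\section{Overview of the paper}\label{s:over}

We apply the delta method of Duke, Friedlander and Iwaniec \cite{DFI} and Heath-Brown \cite{HB96} to the cubic equation alone. We use the version of Marmon and Vishe \cite[Proposition 1.2]{MV}. It states that, for any $B\geq1$ and any integer $t$,
\begin{equation}\label{eq:MV}
\one_{t=0}=\sum_{q\leq B}\int_{|z|<(qB)^{-1+\ve}}p_q(z)c_q(t)e(zt)\d z+O_A(B^{-A})
\end{equation}
for all $A>0$. Here $p_q(z)\ll1$, and $p_q(z)=1+O_A((q/B)^A)$ for $|z|\leq B^{-2}$.

Put $\eta=10^{-4}$ and $B=P^{6/5-\eta}$. Let $r$ be a product of $1200$ distinct primes in $[P^{1/2000},2P^{1/2000}]$, so that $r\asymp P^{3/5}$. We detect $t=0$ by first detecting $r\mid t$ with additive characters, and then applying \eqref{eq:MV} to $t/r$. The fractions that arise are the $\alpha\in\QQ/\ZZ$ for which $r\alpha$ has denominator at most $B$. If $\alpha$ has denominator $k$ then $r\alpha$ has denominator
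\[
k'=k/(k,r).
\]
Substituting $z=r\theta$, we obtain
\begin{equation}\label{eq:N}
N(P)=\sum_{k'\leq B}\ \int_{r|\theta|<(k'B)^{-1+\ve}}p_{k'}(r\theta)F(k,\theta)\d\theta+O(1),
\end{equation}
where the sum is over $k$, and
\[
F(k,\theta)=\sum_{Q(\x)=0}W(\x)c_k(C(\x))e(\theta C(\x)).
\]
We will always write
\[
T=1+P^3|\theta|,\qquad R=kT.
\]
Throughout \eqref{eq:N} we have
\begin{equation}\label{eq:range}
k'T\leq P^{1.201},\qquad R\ll P^{1.801}.
\end{equation}
The major arcs are the pairs $(k,\theta)$ with $k\leq P^\eta$ and $|\theta|\leq P^{\eta-3}$. The other pairs form the minor arcs, and on these $R>P^\eta$.

Since $Q(\x)=0$ implies $k\mid Q(\x)$, we may put
\[
f_k(\x)=c_k(C(\x))\one_{k\mid Q(\x)}
\]
and write $F(k,\theta)=\int_0^1S_k(\theta,\beta)\d\beta$, with
\[
S_k(\theta,\beta)=\sum_{\x\in\ZZ^n}W(\x)f_k(\x)e(\theta C(\x)+\beta Q(\x)).
\]

To explain the number $17$, consider the typical case in which $k=qr$, with $q$ a prime of size $P^{6/5}$, and $T\ll1$. We apply Cauchy's inequality to the residue classes modulo $r$. This removes the factor $f_r$, whose mean square is only $O(1)$. It also makes the phase $\beta Q$ linear, so that no rational approximation to $\beta$ is needed. What remains are correlations of $f_q$. Square-root cancellation in the resulting complete sums gives
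\[
|S_k(\theta,\beta)|^2\ll P^{2n}\{(r/P)^n+(q^{1/2}/P)^n\}\ll P^{8n/5}.
\]
There are about $P^{6/5}$ moduli, each with an interval of length $P^{-3}$. They contribute $P^{4n/5-9/5}$, and this is smaller than $P^{n-5}$ precisely when $n>16$.

The device of first imposing a congruence modulo $r$ is the conductor lowering of Munshi (see \cite{munshi}, for example). The differencing is the $q$-analogue of van der Corput's method, applied to hypersurfaces by Heath-Brown \cite{HB94} and to complete intersections by Marmon \cite{marmon}. Differencing by multiples of a modulus also occurs in \cite[\S4]{BDH}, and differencing is combined with a Kloosterman refinement in \cite{MV}.

Most of our work goes into making the sketch uniform. We must allow for degenerate shifts, for moduli with repeated factors, and for large $T$. Sections \ref{s:geom} and \ref{s:sums} supply the geometry and the complete sums, and Section \ref{s:vdc} contains the main estimate. The minor arcs are treated in Section \ref{s:minor}. There the small prime factors of $r$ let us divide $k$ into two parts of the required sizes. Section \ref{s:major} completes the proof of Theorem \ref{asymp}, and Section \ref{s:end} deduces the other two theorems.

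\section{Geometric preliminaries}\label{s:geom}

A variety has \emph{bounded complexity} if it is defined by $O(1)$ polynomials of degree $O(1)$ in $O(1)$ variables. We use the standard facts that this property passes to irreducible components, to closures of projections, and to closures of the loci where fibres have a given dimension. Such a variety of dimension $d$ has $O(p^d)$ points over $\FF_p$.

We call $I:\FF_p^n\to\{0,\ldots,n\}$ \emph{admissible} if, for each $j$, the set $\{I\geq j\}$ lies in a variety of bounded complexity and codimension at least $j$. Admissibility is preserved by invertible affine substitutions, and by taking the maximum of $O(1)$ functions. The following counting principle is in the spirit of \cite[Lemma 4]{BHB}.

\begin{lemma}\label{lem:cells}
\textup{(i)} If $I$ is admissible then $\FF_p^n$ is a union of $O(1)$ sets, which we call cells, with the following property. To each cell belongs a set $\cI\subset\{1,\ldots,n\}$ such that $I\leq\#\cI$ on the cell, and such that for $i\in\cI$ the coordinate $x_i$ of a point of the cell is determined by $x_1,\ldots,x_{i-1}$.

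\textup{(ii)} For each prime $p\mid d$ let $I_p$ be admissible and let $0\leq\vt_p\leq1$. Then for any cube $\mathcal B$ of side $L\geq\prod_{p\mid d}p^{\vt_p}$ we have
\[
\sum_{\x\in\mathcal B\cap\ZZ^n}\ \prod_{p\mid d}p^{\vt_pI_p(\x)}\ll d^\ve L^n.
\]
\end{lemma}

\begin{proof}
For (i) it suffices to cover an irreducible variety $Z$ of bounded complexity and codimension $j$ by $O(1)$ sets of the stated kind with $\#\cI\geq j$. Let $Z_i$ be the closure of its projection to the first $i$ coordinates. There are $j$ indices with $\dim Z_i=\dim Z_{i-1}$. For each of these there is a polynomial of bounded degree vanishing on $Z_i$, whose leading coefficient with respect to $x_i$ does not vanish identically on $Z_{i-1}$. Away from the zeros of these leading coefficients, each such $x_i$ has $O(1)$ possible values, given the earlier coordinates. The rest of $Z$ is covered by induction on the dimension.

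For (ii) choose a cell for each $p$, which can be done in $O(d^\ve)$ ways. Let $m_i$ be the product of the primes with $i\in\cI_p$. At most $\prod_i(1+L/m_i)$ points of $\mathcal B$ lie in all the chosen cells. Each has weight at most $\prod_i\prod_{p\mid m_i}p^{\vt_p}\leq\prod_i\min(L,m_i)$, and the result follows.
\end{proof}

The \emph{singular locus} of a system of $j$ polynomials will mean the set of common zeros at which the gradients are linearly dependent. It contains every component of the zero set of codimension less than $j$. We need a case of Zak's theorem on tangencies \cite{zak}, in arbitrary characteristic.

\begin{lemma}\label{lem:zak}
Let $G_1,\ldots,G_j$ be forms of degrees $d_i\geq2$, whose projective singular locus has dimension $\sigma$, and let $\v\neq\0$. Then the common projective zeros at which $\v,\nabla G_1,\ldots,\nabla G_j$ are dependent form a variety of dimension at most $\sigma+1$.
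\end{lemma}

\begin{proof}
Otherwise, on cutting by $\sigma+1$ general hyperplanes, we find in this variety a complete irreducible curve that avoids the singular locus. On the curve we have $\v=\sum\lambda_i\nabla G_i$, where $\lambda_i$ is a regular section of $\mathcal O(1-d_i)$. These line bundles have negative degree. Hence every $\lambda_i$ vanishes, which is a contradiction.
\end{proof}

Now suppose that each polynomial of a system has an assigned degree. Its \emph{leading form} is its homogeneous part of that degree, which may be zero. We define $\tau$ to be the larger of two dimensions: that of the affine singular locus of the system, and that of the projective singular locus of the leading forms.

Let $\hX\subset\Aff^n$ be the cone over $X$. It is irreducible, and singular only at the origin. Let $M(\h)$ be the Hessian matrix of $C$ at $\h$. Then
\begin{equation}\label{eq:hess}
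C(\x+\h)-C(\x)=\h\cdot\nabla C(\x)+\x\cdot\nabla C(\h)+C(\h),
\end{equation}
and $\x^TM(\h)\x=2\h\cdot\nabla C(\x)$. Write $\tau(\h)$ for the invariant $\tau$ of the system
\[
C(\x),\quad Q(\x),\quad C(\x+\h)-C(\x),\quad Q(\x+\h)-Q(\x),
\]
with assigned degrees $3,2,2,1$, and let $Z_\h$ be its zero set. For $\h\in\FF_p^n$ we define
\[
J_p(\h)=\begin{cases}
n,&\text{if }\h=\0,\\
n-1,&\text{if }\h\neq\0\text{ and }\nabla Q(\h)=\0,\\
\max\{\tau(\h)+1,\one_{Q(\h)=0}\},&\text{otherwise.}
\end{cases}
\]
A stratification of this kind, for the part at infinity, is used in \cite{HB94,marmon}.

\begin{lemma}\label{lem:J}
The function $J_p$ is admissible for large $p$.
\end{lemma}

\begin{proof}
Since $\rank(Q)\geq n-1$, we need only show that $\{\h:\tau(\h)\geq j-1\}$ has codimension at least $j$, for $j\geq1$. This set is constructible over $\ZZ$, so we may work over $\CC$. We show that the pairs consisting of $\h$ and a singular point, whether affine or at infinity, form a set of dimension at most $n-1$. The claim then follows by considering the fibres over $\h$.

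An affine singular point gives a pair $(\x,\x')=(\x,\x+\h)\in\hX^2$ for which $\nabla C(\x)$, $\nabla Q(\x)$, $\nabla C(\x')$, $\nabla Q(\x')$ are dependent. The pairs with $\x,\x'$ proportional form a set of dimension $n-1$. For any other pair there is a hyperplane tangent to $X$ at both $[\x]$ and $[\x']$. By Lemma \ref{lem:zak} each hyperplane is tangent at only finitely many points. The dual variety is irreducible of dimension $n-2$. By the reflexivity theorem a general tangent hyperplane has a linear contact locus, and so is tangent at just one point. Thus the hyperplanes in question form a family of dimension at most $n-3$, and the pairs $(\x,\x')$ form one of dimension at most $n-1$.

For the points at infinity consider the map
\[
\gamma:(\hX\setminus\{\0\})\times(\Aff^2\setminus\{\0\})\to\Aff^n,\qquad
\gamma(\x,\lambda,\mu)=\lambda\nabla C(\x)+\mu\nabla Q(\x).
\]
The source is smooth of dimension $n$, and the fibres have dimension at most $1$ by Lemma \ref{lem:zak}. By generic smoothness, the locus where $\ker\mathrm{d}\gamma$ has dimension $i$ has dimension at most $n-i+1$. So the union of all the kernels has dimension at most $n+1$.

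If $[\x]$ is a singular point at infinity for $\h$, then $\h$ is tangent to $\hX$ at $\x$, and
\[
\lambda M(\x)\h+\mu\nabla Q(\h)+\lambda'\nabla C(\x)+\mu'\nabla Q(\x)=\0
\]
for some $(\lambda,\mu)\neq(0,0)$ and some $\lambda',\mu'$. This says that $(\h,\lambda',\mu')$ lies in the kernel of $\mathrm{d}\gamma$ at $(\x,\lambda,\mu)$. We may replace $(\x,\lambda,\mu)$ by $(t\x,u\lambda/t,u\mu)$, for any non-zero $t$ and $u$, without changing $([\x],\h)$. The pairs $([\x],\h)$ therefore form a set of dimension at most $n-1$.
\end{proof}

We turn to the Hessian. Call a vector space of quadratic forms \emph{free} if its members have no common non-trivial zero over the algebraic closure. The restriction of a free space to an $i$-dimensional subspace is free, and so has dimension at least $i$. Since $C$ is non-singular, \eqref{eq:hess} and the formula after it show that the forms $M(\h)$ make up a free space. This holds over $\CC$ and modulo every large prime. Part (i) below is a variant of Heath-Brown's bound for the rank of the Hessian \cite{HB83}.

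\begin{lemma}\label{lem:free}
\textup{(i)} Let $\cW$ be a free space in characteristic other than $2$, and let $A_0$ be any quadratic form. The $A\in\cW$ for which $A_0+A$ has corank at least $j$ form a variety of codimension at least $j$.

\textup{(ii)} For $0<\vt<1$ the function $|\det M(\h)|^{-\vt}$ is locally integrable on $\RR^n$, and on $\QQ_p^n$ for every $p$.
\end{lemma}

\begin{proof}
For (i), let $A$ be a general point of an irreducible component, and let $K$ be the kernel of $A_0+A$. For $A'$ near zero, $A_0+A+A'$ has the same corank as its Schur complement on $K$, which is $A'|_K$ plus terms of higher order. The Schur complement vanishes identically along the component. Thus every tangent vector $A'$ satisfies $A'|_K=0$, and the codimension is at least $\dim(\cW|_K)\geq\dim K\geq j$.

For (ii) we first show that $|\det|^{-2\vt}$ is locally integrable on any free space $\cW$ over $\CC$. We use induction on the number $i$ of variables. Let $A\in\cW$ be non-zero and singular, with kernel $K$. The homogeneous part of lowest degree of $\det(A+A')$ is a non-zero multiple of $\det(A'|_K)$, and the induction hypothesis applies to $\cW|_K$. The exponent of integrability of a holomorphic function at a point is at least that of its lowest homogeneous part, by semicontinuity \cite[Main Theorem 0.2]{DK}. Hence $|\det|^{-2\vt}$ is locally integrable away from the origin. Integrability at the origin follows by using polar coordinates, since $\det$ is homogeneous of degree $i\leq\dim\cW$.

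It follows that $\det M(\h)$ has log canonical threshold $1$. That is, on a log resolution over $\QQ$, the order of $\det M$ along any divisor exceeds the order of the Jacobian by at most one. The change of variables formula on this resolution now gives (ii) over every local field of characteristic zero (see \cite{igusa}).
\end{proof}

Put
\[
\cN_Y(\h)=\#\{\y\bmod Y:M(\h)\y\equiv\0\bmod Y\}.
\]
For a prime $p$, let $\nu_l(\h)$ be the number of elementary divisors of $M(\h)$ that are divisible by $p^l$. It depends only on $\h$ modulo $p^l$. We have $\nu_1\geq\nu_2\geq\cdots$ and
\begin{equation}\label{eq:nu}
\cN_{p^e}(\h)=p^{\nu_1(\h)+\cdots+\nu_e(\h)}.
\end{equation}
The Smith normal form of the Hessian is also used in the treatment of the singular series in \cite{ABG}.

\begin{lemma}\label{lem:kernel}
For large $p$, any $l\geq0$ and any $\h_0\in\ZZ^n$, the function $\t\mapsto\nu_{l+1}(\h_0+p^l\t)$ on $\FF_p^n$ is admissible. Moreover $\EE_\h\,\cN_Y(\h)\ll Y^\ve$ for all $Y\geq1$.
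\end{lemma}

\begin{proof}
After a change of basis over $\ZZ_p$, the form $M(\h_0)$ is diagonal, with blocks $A_1$ and $p^lA_0$, where the diagonal entries of $A_1$ are not divisible by $p^l$. Let $K$ be the subspace belonging to the second block. The Schur complement of $M(\h_0+p^l\t)$ on $K$ is congruent to $p^l(A_0+M(\t)|_K)$ modulo $p^{l+1}$. Thus $\nu_{l+1}$ is the corank of $A_0+M(\t)|_K$ modulo $p$. The first claim follows from Lemma \ref{lem:free}(i).

Consequently $p^{\nu_{l+1}}$ has mean $O(1)$ on each residue class modulo $p^l$. By \eqref{eq:nu} we get $\EE\,\cN_{p^e}\leq c^e$ for some constant $c$. This is at most $p^{e\ve}$ for all but finitely many $p$. For each remaining prime we use
\[
\cN_{p^e}(\h)\leq\min(p^{en},|\det M(\h)|_p^{-1})\leq p^{en\ve}|\det M(\h)|_p^{-1+\ve}
\]
and Lemma \ref{lem:free}(ii). The second claim follows by multiplicativity.
\end{proof}

\section{Complete exponential sums}\label{s:sums}

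For a variety $Z$ in affine space over $\FF_p$ we write
\[
E(Z,\v)=\sum_{\x\in Z(\FF_p)}e_p(\v\cdot\x).
\]
Our first lemma is the stratification theorem of Katz and Laumon \cite{KL} and Fouvry and Katz \cite{FK}, in a form that is uniform in $Z$ (compare \cite{BKW}).

\begin{lemma}\label{lem:strat}
Let $Z\subset\Aff^n$ have bounded complexity and dimension at most $N$. Then there is an admissible function $I$ with $E(Z,\v)\ll p^{(N+I(\v))/2}$.
\end{lemma}

\begin{proof}
The constant $\ell$-adic sheaf on $Z$, shifted by $N$, is semiperverse. Hence so is its Fourier transform \cite{KL}. This means that the $\v$ with $H_c^{N+i}(Z_{\overline{\FF}_p},\mathcal L_{\v\cdot\x})\neq0$ form a set of codimension at least $i$, where $\mathcal L_{\v\cdot\x}$ is the Artin--Schreier sheaf. By \cite[\S6]{QST} the Fourier transform has bounded complexity. Thus the Betti numbers are $O(1)$, and the closures of these sets have bounded degree. Let $I(\v)$ be the largest $i\geq0$ for which the group is non-zero, or $0$ if there is none. The bound follows from Deligne's theorem on weights \cite{deligne}.
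\end{proof}

We also need a bound in terms of $\tau$ that holds for every $\v$. The proof uses Hooley's method of moments \cite{hooley82}.

\begin{lemma}\label{lem:uniform}
Let $p$ be large. Let $Z$ be the zero set of $j\leq3$ polynomials over $\FF_p$ in $N+j\leq n$ variables, with assigned degrees $2$ or $3$ and invariant $\tau$. Suppose that $N\geq2$ and $\dim Z\leq N$. Then
\[
E(Z,\v)=p^N\one_{\v=\0}+O(p^{(N+\tau+1)/2}).
\]
\end{lemma}

\begin{proof}
The estimate is trivial unless $\tau\leq N-2$. In that case the homogenised system defines a complete intersection $\overline Z$ of dimension $N$, and its section $Z_\infty$ by $x_0=0$ has dimension $N-1$. Both have singular loci of dimension at most $\tau$. We use the theorem of Hooley and Katz \cite{hooley91}: a projective complete intersection of bounded complexity over $\FF_q$, of dimension $d$ and with a singular locus of dimension at most $\sigma$, has
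\[
(q^{d+1}-1)/(q-1)+O(q^{(d+\sigma+1)/2})
\]
points. This settles the case $\v=\0$.

Let $\v\neq\0$, and let $\overline Z_t$ be the section of $\overline Z$ by $\v\cdot\x=tx_0$. By Lemma \ref{lem:zak} its singular locus has dimension at most $\tau+1$. This dimension is upper semicontinuous in $t\in\PP^1$, and it is at most $\tau$ for $t=\infty$. So it is at most $\tau$ for all but $O(1)$ values of $t$.

Let $q=p^l$, and let $n(t)$ be the number of $\x\in Z(\FF_q)$ with $\v\cdot\x=t$. The part of $\overline Z_t$ at infinity does not depend on $t$. Hence there is a number $n_0$ such that $n(t)-n_0\ll q^{(N+\tau)/2}$ for all but $O(1)$ elements $t\in\FF_q$, while $n(t)-n_0\ll q^{(N+\tau+1)/2}$ for the others. For $\lambda\in\FF_p^*$ put
\[
E_l(\lambda)=\sum_{\x\in Z(\FF_q)}e_p(\lambda\operatorname{Tr}_{\FF_q/\FF_p}(\v\cdot\x)).
\]
Parseval's identity gives
\begin{equation}\label{eq:moment}
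\sum_{\lambda\in\FF_p^*}|E_l(\lambda)|^2\leq q\sum_{t\in\FF_q}|n(t)-n_0|^2\ll p^{l(N+\tau+2)},
\end{equation}
with an implied constant independent of $l$ and $p$.

We have $E_l(1)=\sum_ia_i\omega_i^l$, with distinct algebraic numbers $\omega_i$ and non-zero integers $a_i$. Here $\sum|a_i|\ll1$, by Bombieri \cite{bombieri}. By Deligne \cite{deligne}, all conjugates of $\omega_i$ have the same modulus $p^{w_i/2}$, with $w_i\in\ZZ$. The sums $E_l(\lambda)$ are obtained from $E_l(1)$ by Galois conjugation. So if $w_0=\max w_i$, the mean value over $l$ of $p^{-lw_0}|E_l(\lambda)|^2$ is at least $1$ for each $\lambda$. If $w_0\geq N+\tau+2$, then \eqref{eq:moment} gives $p-1\ll1$. Hence $w_0\leq N+\tau+1$ for large $p$, as required.
\end{proof}

We can now estimate the correlation sums
\[
K_q(\h,\v)=\sum_{\x\bmod q}f_q(\x+\h)f_q(\x)e_q(\v\cdot\x).
\]

\begin{lemma}\label{lem:K}
Let $\frac14\leq\vt\leq\frac12$ and $\psi=\frac12-\vt$. Let $p$ be large and let $\h\in\ZZ^n$. Then there are admissible functions $I$ and $I'$, depending on $\h$, such that
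\begin{align*}
K_p(\h,\v)&\ll p^{n/2+\psi}\,p^{\vt J_p(\h)+\psi I(\v)},\\
K_{p^2}(\h,\v)&\ll p^{n+2}\,p^{2\vt J_p(\h)+2\psi I'(\v)}.
\end{align*}
\end{lemma}

\begin{proof}
We work modulo $p$ and write $J=J_p(\h)$. If $\h\neq\0$ then $\hX$ and $\hX-\h$ are distinct, since their singular points differ. Thus $\dim Z_\h\leq n-3$ for $\h\neq\0$.

We begin with $K_p$. Suppose that $\h=\0$. We have $f_p^2=(p^2-2p)\one_{\hX}+\one_{Q=0}$, so Lemma \ref{lem:uniform} gives $K_p\ll p^{(n+3)/2}$ for $\v\neq\0$. Trivially $K_p\ll p^n$ for $\v=\0$. Since $\vt n\geq\frac32$, we may take $I(\v)=n\one_{\v=\0}$.

Now let $\h\neq\0$. Define $Z_\h''$ by $Q(\x)=Q(\x+\h)=0$, and $Z'_\h$ by the further equation $C(\x)=0$. Then
\begin{equation}\label{eq:four}
K_p(\h,\v)=p^2E(Z_\h,\v)-pE(Z_\h',\v)-pE(Z'_{-\h}-\h,\v)+E(Z''_\h,\v).
\end{equation}
These four varieties have dimensions at most $n-3$, $n-2$, $n-2$ and $n-1$. Lemma \ref{lem:strat} therefore gives $K_p\ll p^{(n+1+I(\v))/2}$, with $I$ admissible. We claim that also
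\begin{equation}\label{eq:KJ}
K_p(\h,\v)\ll p^{(n+J)/2}.
\end{equation}
The first part of the lemma then follows, since $\frac12\min(J,I+1)\leq\vt J+\psi(I+1)$.

If $J\geq n-2$ then \eqref{eq:KJ} follows from the trivial bound $K_p\ll p^{n-1}$. Otherwise $\nabla Q(\h)\neq\0$ and $\tau(\h)\leq n-4$, so that $\dim Z_\h\leq n-4$. All four varieties lie in the hyperplane
\[
\Pi:\quad\nabla Q(\h)\cdot\x=-Q(\h),
\]
and we apply Lemma \ref{lem:uniform} there.

At infinity, $Z_\h'$ and $Z_\h''$ are hyperplane sections of $X$ and of the quadric $Q=0$. By Lemma \ref{lem:zak} these sections have singular loci of dimensions at most $0$ and $1$ respectively. If $Q(\h)=0$, then $Z'_\h$ and $Z''_\h$ are the cones over these sections. If $Q(\h)\neq0$, then $\Pi$ is an affine chart of $\PP^{n-1}$, and they are open subsets of $X$ and of the quadric. Since $J\geq\one_{Q(\h)=0}$, we conclude that $\tau\leq J$ for $Z'_{\pm\h}$ and that $\tau\leq J+1$ for $Z''_\h$. For $Z_\h$ we have $\tau\leq J-1$.

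Each of the four error terms in \eqref{eq:four} is therefore $O(p^{(n+J)/2})$. Main terms occur only when $\v\cdot\x$ is constant on $\Pi$, and then they cancel, because $p^2p^{n-4}-2p\cdot p^{n-3}+p^{n-2}=0$. This proves \eqref{eq:KJ}.

We turn to $K_{p^2}$, which equals
\[
p^{-4}\sum_{\x,\boldsymbol\lambda}e_{p^2}\big(\lambda_1C(\x)+\lambda_2Q(\x)+\lambda_3C(\x+\h)+\lambda_4Q(\x+\h)+\v\cdot\x\big).
\]
The variables run modulo $p^2$, with $p\nmid\lambda_1\lambda_3$. On summing over each residue class modulo $p$, we see that only critical points of the phase contribute. Thus $K_{p^2}\ll p^{n+d(\v)}$, where $d(\v)$ is the dimension of the set of $(\x,\boldsymbol\lambda)\in Z_\h\times\Aff^4$ with $\lambda_1\lambda_3\neq0$ and
\begin{equation}\label{eq:lagr}
\lambda_1\nabla C(\x)+\lambda_2\nabla Q(\x)+\lambda_3\nabla C(\x+\h)+\lambda_4\nabla Q(\x+\h)=-\v.
\end{equation}
These sets are the fibres of a map from a variety of dimension at most $n+2$. Hence $I'(\v)=\max(d(\v)-2,0)$ is admissible. Since $\min(J,I')\leq2\vt J+2\psi I'$, it remains to show that $d(\v)\leq J+2$.

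This is clear for $\h=\0$. If $\h\neq\0$ then one of $\x$ and $\x+\h$ is non-zero. The gradients in \eqref{eq:lagr} therefore span a space of dimension at least $2$, and for each $\x$ the vector $\boldsymbol\lambda$ is confined to a plane. Hence $d(\v)\leq n-1$, and we may suppose that $J\leq n-4$. In particular $\nabla Q(\h)\neq\0$.

The singular points of $Z_\h$ contribute dimension at most $\tau(\h)+2$. At a non-singular point $\boldsymbol\lambda$ is unique. If $\v$ is a multiple of $\nabla Q(\h)=\nabla Q(\x+\h)-\nabla Q(\x)$, then this unique solution has $\lambda_1=\lambda_3=0$, and is excluded. For any other $\v$, the point $\x$ lies in the subvariety of $Z_\h$ on which $\v$ and the four gradients are dependent. At the points at infinity of this subvariety, $\v$ and the gradients of the leading forms are dependent. By Lemma \ref{lem:zak}, applied in the hyperplane $\nabla Q(\h)\cdot\x=0$, such points form a set of dimension at most $\tau(\h)+1$. The subvariety therefore has dimension at most $\tau(\h)+2\leq J+1$. This completes the proof.
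\end{proof}

The last lemma of this section deals with the singular series. For $\alpha,\beta\in\QQ/\ZZ$ and $\bxi\in\QQ^n$, put
\[
\cS(\alpha,\beta;\bxi)=\EE_\x\,e(\alpha C(\x)+\beta Q(\x)+\bxi\cdot\x).
\]

\begin{lemma}\label{lem:series}
Let $k$ denote the denominator of $\alpha$, and $l$ the denominator of $k\beta$. Then for $A\geq1$ we have
\[
\sum_{\substack{\alpha,\beta\in\QQ/\ZZ\\ \max(k,l)\geq A}}|\cS(\alpha,\beta;\bxi)|\ll A^{-1/20}.
\]
Moreover, uniformly for integers $s\geq1$ and $t$, we have
\begin{equation}\label{eq:density}
\#\{\x\bmod s:C(\x)\equiv t,\ Q(\x)\equiv0\bmod s\}\ll s^{n-2}.
\end{equation}
\end{lemma}

\begin{proof}
We difference $\cS$ with a shift $\h$, and then square the resulting quadratic sum. By Lemma \ref{lem:kernel} this gives
\[
|\cS|^2\leq\EE_\h\big(k^{-n}\cN_k(\h)\big)^{1/2}\ll k^{-n/2+\ve}.
\]
Alternatively, we apply Cauchy's inequality to the residue classes modulo $k$, on which $\alpha C$ is constant modulo $1$. Since $\rank(Q)\geq16$, we get
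\[
|\cS|^2\leq\EE_\z\big|\EE_\x\,e(k\beta\nabla Q(\z)\cdot\x)\big|\ll l^{-16}.
\]
Hence
\[
\cS\ll(k^{-17/4+\ve})^{0.72}(l^{-8})^{0.28}\ll k^{-3.06+\ve}l^{-2.24}.
\]
At most $k^2l$ pairs $(\alpha,\beta)$ have given values of $k$ and $l$, and the first claim follows. For the second, note that the left hand side of \eqref{eq:density} equals $s^{n-2}\sum\cS(\alpha,\beta;\0)e(-\alpha t)$, summed over $\alpha,\beta\in s^{-1}\ZZ/\ZZ$.
\end{proof}

\section{Van der Corput differencing}\label{s:vdc}

The weight $W(\x)$ is a linear combination, with bounded coefficients, of $O(1)$ functions $w(\x/P)e(\bxi\cdot\x)$. In the proofs of this section we replace it by one of these. For cube-free $q$ we write $q_\flat=q/\rad(q)$. Our main estimate is the following.

\begin{lemma}\label{lem:vdc}
Let $k=qsY$, where $q$ is cube-free and $(q,sY)=1$. Put $D=qYT$, and suppose that
\begin{equation}\label{eq:U}
D^{1/4}\leq U\leq\min\{D^{1/2},\,PD^{-1/2},\,P/s\}.
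\end{equation}
Then, uniformly for $\beta\in\RR$, we have
\[
S_k(\theta,\beta)\ll P^{n+\ve}\,Yq_\flat\,D^{1/4}U^{-(n+1)/2}.
\]
\end{lemma}

\begin{proof}
Write $U=D^\vt$ with $\frac14\leq\vt\leq\frac12$, and put
\[
\psi=\tfrac12-\vt,\qquad V=D^\psi,\qquad H=P/s.
\]
By \eqref{eq:U} we have $D\leq P^{4/3}$, $V\geq D/P$ and $H\geq U$.

We begin by removing the modulus $s$. For $1\leq a\leq Y$ with $(a,Y)=1$, let
\[
g_a(t)=\sum_{\substack{b\bmod s\\(a+bY,sY)=1}}e_s(bt).
\]
Then $c_{sY}(t)=\sum_ae_{sY}(at)g_a(t)$, and $\sum_{t\bmod s}|g_a(t)|^2\leq s^2$. The function $g(\x)=g_a(C(\x))\one_{s\mid Q(\x)}$ has period $s$, and $\EE|g|^2\ll1$ by \eqref{eq:density}. We also have
\[
\one_{sY\mid Q(\x)}=\one_{s\mid Q(\x)}\,Y^{-1}\sum_{b\bmod Y}e_{sY}(bQ(\x)).
\]
It follows that $S_k(\theta,\beta)\ll Y|S|$ for some sum of the shape
\[
S=\sum_\x w(\x/P)g(\x)f_q(\x)e\Big(\Big(\frac a{sY}+\theta\Big)C(\x)+\beta'Q(\x)+\bxi\cdot\x\Big).
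\]
We apply Cauchy's inequality to the residue classes modulo $s$, and use \eqref{eq:hess}. This gives
\[
|S|^2\ll s^n\sum_{|\h|\ll H}|\cT(\h)|,
\]
where
\[
\cT(\h)=\sum_\x w_\h(\x/P)f_q(\x+s\h)f_q(\x)e\big((a/Y+s\theta)\,\h\cdot\nabla C(\x)+\bxi_\h\cdot\x\big).
\]
Here $w_\h(\x)=w(\x+\h/H)w(\x)$, and $\bxi_\h\in\RR^n$ is a vector whose value is immaterial. Since $V=D^{1/2}/U$, the lemma will follow once we show that
\begin{equation}\label{eq:goal}
\sum_{|\h|\ll H}|\cT(\h)|\ll P^{n+\ve}H^nq_\flat^2\,VU^{-n}.
\end{equation}

\medskip
Poisson summation modulo $qY$ yields
\[
\cT(\h)=\Big(\frac P{qY}\Big)^n\sum_{\v\in\ZZ^n}K_q(s\h,\overline Y\v)\,G(\overline q\v)\,\Phi\Big(P\bxi_\h-\frac{P\v}{qY}\Big),
\]
where $Y\overline Y\equiv1\bmod q$ and $q\overline q\equiv1\bmod Y$, and
\begin{align*}
G(\v)&=\sum_{\x\bmod Y}e_Y(a\h\cdot\nabla C(\x)+\v\cdot\x),\\
\Phi(\z)&=\int_{\RR^n}w_\h(\x)e(s\theta P^2\,\h\cdot\nabla C(\x)+\z\cdot\x)\d\x.
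\end{align*}
We estimate the three factors in turn.

Write $q=\prod p^{e_p}$. The sum $K_q$ factors over the prime powers $p^{e_p}$, with $\v$ multiplied by a unit in each factor. Since $q^\psi\leq V$, Lemma \ref{lem:K} gives
\[
K_q(s\h,\overline Y\v)\ll P^\ve q^{n/2}q_\flat^2\,V\prod_{p\mid q}p^{e_p(\vt J_p(s\h)+\psi I_p(\v))},
\]
with admissible functions $I_p$ depending on $\h$. For the finitely many primes that are not large we use the trivial bound and take $J_p=I_p=0$.

Next, we have
\[
|G(\v)|^2=Y^n\sum_{\substack{\y\bmod Y\\ M(\h)\y\equiv\0\bmod Y}}e_Y(a\h\cdot\nabla C(\y)+\v\cdot\y),
\]
and the summand is a character of the group of summation. Hence $|G|^2\leq Y^n\cN_Y(\h)$. Moreover $G(\overline q\v)$ vanishes unless $\v$ lies in one coset of a lattice of index $\cN_Y(\h)$ containing $Y\ZZ^n$. Choose a triangular basis for this lattice. We obtain divisors $y_1,\ldots,y_n$ of $Y$, with product $\cN_Y(\h)$, such that on the coset $v_i$ is determined modulo $y_i$ by $v_1,\ldots,v_{i-1}$.

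Finally, the phase in $\Phi$ is quadratic, with Hessian $\theta P^3M(\h/H)$. Let $\lambda_i\ll1$ be the eigenvalues of $M(\h/H)$, in increasing order, and put
\[
\mu_i=1+P^3|\theta\lambda_i|,\qquad
L(\h)=\prod_{i=1}^n\frac T{\mu_i}\ll\prod_{i=1}^n(T^{-1}+|\lambda_i|)^{-1}.
\]
We use coordinates in an orthonormal basis of eigenvectors. Squaring $\Phi$ and integrating by parts, we find that
\[
|\Phi(\z)|^2\ll\int_{|\y|\ll1}\prod_i(1+P^3|\theta\lambda_iy_i|)^{-2}\d\y\ll\prod_i\mu_i^{-1}=T^{-n}L(\h).
\]
Repeated integration by parts also gives $\Phi(\z)\ll_A(|z_i|/\mu_i)^{-A}$ for any $A>0$, once $|z_i|\geq P^\ve\mu_i$. At the cost of an error $O(1)$ in $\cT(\h)$, we may therefore confine $\v$ to an ellipsoid with semi-axes of order $P^{\ve-1}qY\mu_i$.

An ellipsoid is the image of a ball under a lower triangular affine map. The diagonal entries of such a map lie between its extreme singular values. So there are numbers $1\ll\ell_i\ll T$, with $\prod\ell_i=\prod\mu_i$, such that $v_i$ is confined to an interval of length
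\[
\ll P^{\ve-1}qY\ell_i\leq P^\ve V\ell_i/T
\]
once $v_1,\ldots,v_{i-1}$ are given.

\medskip
We now sum over the $\v$ that lie in both the coset and the ellipsoid. We claim that
\begin{equation}\label{eq:vsum}
\sum_\v\prod_{p\mid q}p^{e_p\psi I_p(\v)}\ll P^\ve V^n\big(\cN_Y(\h)L(\h)\big)^{-\psi}.
\end{equation}
Choose a cell for each $I_p$, as in Lemma \ref{lem:cells}(i). There are $O(P^\ve)$ choices. Let $m_i$ be the product of the primes $p\mid q$ with $i\in\cI_p$, and let $q_i=\prod_{p\mid m_i}p^{e_p}\leq m_i^2$. On the chosen cells the summand is at most $\prod q_i^\psi$. The number of $\v$ is
\[
\ll P^\ve\prod_{i=1}^n\Big(1+\frac V{m_iy_iT/\ell_i}\Big).
\]
We have $q_iy_iT/\ell_i\ll D$, $y_iT/\ell_i\gg1$ and $\psi\leq\frac12$. Thus $(q_iy_iT/\ell_i)^\psi$ is $O(V)$, and is also $O(m_iy_iT/\ell_i)$. The $i$th factor above is therefore $O(V(q_iy_iT/\ell_i)^{-\psi})$. Since $\prod_i(y_iT/\ell_i)=\cN_Y(\h)L(\h)$, this proves \eqref{eq:vsum}.

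Collecting these estimates, and noting that $VD^{-1/2}=U^{-1}$, we obtain
\[
\cT(\h)\ll P^{n+\ve}q_\flat^2\,VU^{-n}\Lambda(\h)^\vt,\qquad
\Lambda(\h)=\cN_Y(\h)L(\h)\prod_{p\mid q}p^{e_pJ_p(s\h)}.
\]
The error $O(1)$ has been absorbed, since $U\leq P$ and $\Lambda(\h)\gg1$.

\medskip
To complete the proof of \eqref{eq:goal} we show that
\begin{equation}\label{eq:hsum}
\sum_{|\h|\ll H}\Lambda(\h)^\vt\ll P^\ve H^n.
\end{equation}
For $p^e\,\|\,Y$ write $\vt e=l_p+\vt_p$, with $l_p\in\ZZ$ and $0\leq\vt_p<1$. Put $Y_1=\prod p^{l_p}$. Since the $\nu_l$ in \eqref{eq:nu} are non-increasing, we have
\[
\cN_Y(\h)^\vt\leq\cN_{Y_1}(\h)\prod_{p\mid Y}p^{\vt_p\nu_{l_p+1}(\h)},
\]
where each $\nu$ refers to the relevant prime. Primes that are not large contribute $O(1)$ to the last product. Similarly
\[
L(\h)^\vt\ll L_1(\h/H),\qquad L_1=\prod_{i=1}^n(T^{-\vt}+|\lambda_i|)^{-1}.
\]

Cover the range of $\h$ by cubes of side $HT^{-\vt}$. In each cube the $\lambda_i$ vary by $O(T^{-\vt})$, so $L_1$ varies by at most a constant factor. Split each cube into residue classes $\h=\h_0+Y_1\t$. Then $\cN_{Y_1}(\h)=\cN_{Y_1}(\h_0)$, and $\t$ runs over a cube of side
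\[
\frac H{T^\vt Y_1}\geq\frac{D^\vt}{T^\vt Y_1}=\prod_{p\mid q}p^{e_p\vt}\prod_{p\mid Y}p^{\vt_p}.
\]
By Lemmas \ref{lem:J} and \ref{lem:kernel}, the functions $J_p(s\h)$ and $\nu_{l_p+1}(\h)$ are admissible in $\t$ for large $p$. Moreover $e_p\vt\leq1$. We may therefore apply Lemma \ref{lem:cells}(ii) to the sum over $\t$. On summing over the classes and the cubes, we find that the left hand side of \eqref{eq:hsum} is
\[
\ll P^\ve H^n\,\big(\EE\,\cN_{Y_1}\big)\int_{|\y|\ll1}L_1(\y)\d\y.
\]
The mean value is $O(P^\ve)$ by Lemma \ref{lem:kernel}. So is the integral, by Lemma \ref{lem:free}(ii), since $L_1(\y)\leq T^{n\ve}|\det M(\y)|^{-1+\ve}$. This proves \eqref{eq:hsum}, and with it the lemma.
\end{proof}

Lemma \ref{lem:vdc} takes no account of $\beta$. When $R$ is small we supplement it with Weyl's inequality. Suppose that $R\leq P$, and put $P_1=P/R$. Let $u\leq P_1$ be the least positive integer with $\|uk^2\beta\|\leq1/P_1$, which exists by Dirichlet's theorem. We define
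\[
\Omega(\beta)=u+P_1^2\|uk^2\beta\|.
\]
Then $1\leq\Omega(\beta)\leq2P_1$, and for any $A\geq1$ we have
\begin{equation}\label{eq:meas}
\operatorname{meas}\{\beta\in[0,1]:\Omega(\beta)\leq A\}\ll(AR/P)^2.
\end{equation}

\begin{lemma}\label{lem:weyl}
Let $R\leq P$, and let $g$ be a function on $\ZZ^n$ with period $k$. Then
\[
\sum_\x W(\x)g(\x)e(\theta C(\x)+\beta Q(\x))\ll P^{n+\ve}\,\Omega(\beta)^{-8}\,\EE|g|.
\]
\end{lemma}

\begin{proof}
Write $\x=\y+k\z$, with $\y$ running modulo $k$, and divide the range of $\z$ into $O(T^n)$ boxes of side at most $P_1$. The derivatives of order $j$ of $w(\x/P)e(\theta C(\x))$ with respect to $\z$ are $O(P_1^{-j})$. We may therefore remove this factor by partial summation. We are left with sums over boxes of $e(\beta k^2Q(\z)+\bxi'\cdot\z)$. Since $\rank(Q)\geq16$, the squared modulus of each such sum is
\[
\ll P_1^{2n-32}\Big(\sum_{|t|\ll P_1}\min(P_1,\|k^2\beta t\|^{-1})\Big)^{16}\ll P_1^{2n+\ve}\Omega(\beta)^{-16},
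\]
as in the usual proof of Weyl's inequality. The lemma follows on summing over the boxes and over $\y$.
\end{proof}

\section{Minor arc contribution}\label{s:minor}

Let $\kappa(k)$ be the product of the primes that divide $k$ but not $r$. Since $r$ is square-free, we have
\begin{equation}\label{eq:kappa}
k'=\kappa(k)\,k/\rad(k).
\end{equation}

\begin{lemma}\label{lem:minor}
If $R>P^\eta$ and \eqref{eq:range} holds, then
\[
\kappa(k)\,T\,F(k,\theta)\ll P^{n-2-\eta/6}.
\]
\end{lemma}

\begin{proof}
Write $k=q_0k_3$, where $q_0$ is cube-free, $k_3$ is cube-full and $(q_0,k_3)=1$. We distinguish three ranges for $R$. In each we use Lemma \ref{lem:vdc}, together with the inequality $U^{-(n+1)/2}\leq U^{-9}$.

Suppose first that $R\leq P$. We take $q=q_0$, $s=1$, $Y=k_3$ and $U=R^{1/2}$. Then $D=R$, and
\[
S_k(\theta,\beta)\ll P^{n+\ve}Yq_\flat R^{-17/4}.
\]
By \eqref{eq:density} we have $\EE|f_k|\ll k^{-2}\sum_{t\bmod k}|c_k(t)|\ll k^{-1+\ve}$. Lemma \ref{lem:weyl} therefore gives
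\[
S_k(\theta,\beta)\ll P^{n+\ve}k^{-1}\Omega(\beta)^{-8}.
\]
We take the geometric mean of these two bounds with weights $\frac34$ and $\frac14$. By \eqref{eq:meas} we have $\int_0^1\Omega(\beta)^{-2}\d\beta\ll P^{\ve-2}R^2$, and so
\[
F(k,\theta)\ll P^{n-2+\ve}R^{-19/16}(Yq_\flat)^{3/4}k^{-1/4}.
\]
Now $\rad(k)(Yq_\flat)^{3/4}k^{-1/4}\leq k$. Indeed, when $p^e\,\|\,k$ the exponent of $p$ on the left is $\frac34$ for $e=1$, is $\frac54$ for $e=2$, and is $1+\frac e2$ for $e\geq3$. Hence
\[
\kappa(k)TF(k,\theta)\ll P^{n-2+\ve}R^{-3/16},
\]
which suffices since $R>P^\eta$.

Suppose next that $P<R\leq P^{1.14}$. We keep the same $q$, $s$ and $Y$, but take $U=PR^{-1/2}$. This satisfies \eqref{eq:U}. Since $\rad(k)Yq_\flat=k\rad(k_3)\leq k^{4/3}$, we obtain
\[
\kappa(k)TF(k,\theta)\ll P^{n+\ve}R^{4/3}R^{1/4}(PR^{-1/2})^{-9}=P^{n-9+\ve}R^{73/12}.
\]
This is $O(P^{n-2.06})$.

Suppose finally that $R>P^{1.14}$. We start from
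\[
q=q_0,\qquad s=\rad(k_3),\qquad Y=k_3/\rad(k_3).
\]
For this choice $D=R/s\geq R^{2/3}>P^{0.76}$, and $s\leq Y^{1/2}\leq D^{1/2}$. If $D\leq P^{1.201}$ we keep it.

Otherwise we take the primes $p\mid(q_0,r)$ one at a time, and move the full power of $p$ from $q$ to $s$. We stop as soon as $D\leq P^{1.201}$. This must happen, for once all these primes have been moved we have $(k,r)\mid s$, and then $D=R/s\leq k'T\leq P^{1.201}$ by \eqref{eq:range}. Each step divides $D$ by at most $p^2\ll P^{0.001}$. Thus at the end $D\gg P^{1.2}$, and $s=R/D\ll P^{0.601}$.

In both cases we have
\[
P^{0.76}\leq D\leq P^{1.201},\qquad s\ll P^{0.601},\qquad Yq_\flat\leq k/\rad(k).
\]
We take $U=\min\{D^{1/2},PD^{-1/2},P/s\}$. Then $U\gg\min\{D^{1/2},P^{0.399}\}$ and \eqref{eq:U} holds. Moreover
\[
D^{1/4}U^{-9}\ll D^{-17/4}+P^{0.301-3.591}\ll P^{-3.23}.
\]
By \eqref{eq:kappa} and \eqref{eq:range} we have $\kappa(k)TYq_\flat\leq k'T\leq P^{1.201}$. Hence
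\[
\kappa(k)TF(k,\theta)\ll P^{n+1.201-3.23+\ve}\ll P^{n-2.02},
\]
which completes the proof.
\end{proof}

Since $r$ has $O(1)$ prime factors, Rankin's method gives
\[
\sum_{k\leq P^2}\frac1{\kappa(k)}\leq P^{2\ve}\prod_{p\mid r}\frac1{1-p^{-\ve}}\prod_{p\nmid r}\Big(1+\frac1{p(p^\ve-1)}\Big)\ll P^{2\ve}.
\]
We also have $\int_{|\theta|\leq1}T^{-1}\d\theta\ll P^{-3}\log P$. It now follows from Lemma \ref{lem:minor} that the minor arcs contribute $O(P^{n-5-\eta/7})$ to \eqref{eq:N}.

\section{Major arc contribution}\label{s:major}

On the major arcs we have $r|\theta|\ll P^{\eta-12/5}$, so that $r|\theta|\leq B^{-2}$. They therefore lie within the range of integration in \eqref{eq:N}, and we may replace $p_{k'}(r\theta)$ by $1$ with a total error $O(1)$. Their contribution is then
\begin{equation}\label{eq:major}
\sum_{k\leq P^\eta}\ \sum_\alpha\ \int_{|\theta|\leq P^{\eta-3}}\int_0^1S(\alpha+\theta,\beta)\d\beta\d\theta,
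\end{equation}
where $\alpha\in\QQ/\ZZ$ runs over the fractions with denominator $k$, and
\[
S(\alpha,\beta)=\sum_\x W(\x)e(\alpha C(\x)+\beta Q(\x)).
\]

Let $\mathfrak M_k\subset\RR/\ZZ$ consist of the points $b+\phi$ for which $kb$ is rational with denominator at most $P^{6\eta}$, and $|\phi|\leq P^{6\eta-2}$. These intervals are disjoint. Since $R\leq2P^{2\eta}$, any $\beta$ with $\Omega(\beta)\leq\frac14P^{2\eta}$ lies in $\mathfrak M_k$. Lemma \ref{lem:weyl} and \eqref{eq:meas} therefore show that
\[
\int_{\beta\notin\mathfrak M_k}|S(\alpha+\theta,\beta)|\d\beta\ll P^{n+\ve}(R/P)^2P^{-12\eta}\ll P^{n-2-8\eta+\ve}.
\]
The points $\alpha+\theta$ fill a set of measure $O(P^{3\eta-3})$. So these $\beta$ contribute $O(P^{n-5-4\eta})$ to \eqref{eq:major}.

For $\beta=b+\phi\in\mathfrak M_k$ we split $\x$ into residue classes to a modulus $O(P^{7\eta})$, and compare each sum with an integral. This gives
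\[
S(\alpha+\theta,b+\phi)=P^n\cS(\alpha,b)\,\Psi(\theta P^3,\phi P^2)+O(P^{n-1+13\eta}),
\]
where
\begin{align*}
\cS(\alpha,b)&=\EE_\x\,\one_{\x\equiv\x_0\bmod m}\,e(\alpha C(\x)+bQ(\x)),\\
\Psi(\gamma_3,\gamma_2)&=\int_{\RR^n}w(\x)e(\gamma_3C(\x)+\gamma_2Q(\x))\d\x.
\end{align*}
There are $O(P^{15\eta})$ pairs $(\alpha,b)$, each with a box of measure $O(P^{7\eta-5})$. The error term thus contributes $O(P^{n-6+35\eta})$ in total.

The mean value $\cS(\alpha,b)$ is a combination of $O(1)$ of the sums in Lemma \ref{lem:series}. Hence the singular series
\[
\mathfrak S=\sum_{\alpha,b\in\QQ/\ZZ}\cS(\alpha,b)
\]
converges absolutely, and our truncation of it is in error by $O(P^{-\eta/20})$. The gradients of $C$ and $Q$ are independent on the support of $w$, so integration by parts gives $\Psi(\gamma_3,\gamma_2)\ll_A(1+|\gamma_3|+|\gamma_2|)^{-A}$ for all $A$. We may therefore complete the integral to
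\[
\mathfrak I=\iint_{\RR^2}\Psi(\gamma_3,\gamma_2)\d\gamma_3\d\gamma_2.
\]
Together with Section \ref{s:minor}, this proves the asymptotic formula of Theorem \ref{asymp}, with $\delta=\eta/20$.

By Fourier inversion, $\mathfrak I$ is the integral of $w$ over the real zeros of $C=Q=0$ with respect to the Leray measure. It is positive if $w$ is positive at one of them. The series $\mathfrak S$ is the absolutely convergent product of the local densities
\[
\lim_{e\to\infty}p^{-e(n-2)}\#\{\x\in(\x_0+m\ZZ_p^n)/p^e\ZZ_p^n:C(\x)\equiv Q(\x)\equiv0\bmod{p^e}\}.
\]
Every non-trivial $p$-adic zero is non-singular. By Hensel's lemma the density at $p$ is therefore positive as soon as $\x_0+m\ZZ_p^n$ contains such a zero. This completes the proof of Theorem \ref{asymp}.

\section{Proof of Theorems \ref{main} and \ref{sing}}\label{s:end}

For Theorem \ref{main} we may assume that $C$ is non-singular. Suppose that $X$ has points over every completion of $\QQ$. Let $\Sigma$ be a finite set of places containing $\infty$, and let points $[\x_v]\in X(\QQ_v)$ be given for $v\in\Sigma$. We scale so that $\x_p$ is a primitive vector in $\ZZ_p^n$ for each prime $p\in\Sigma$.

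Let $m$ be a product of high powers of these primes, and choose $\x_0$ with $\x_p\in\x_0+m\ZZ_p^n$ for each of them. Take $w$ to be positive at $\x_\infty$, and supported in a small neighbourhood of this point. Then Theorem \ref{asymp} applies with $\mathfrak S\mathfrak I>0$. So $N(P)>0$ for large $P$. Any vector counted by $N(P)$ gives a rational point of $X$ close to $[\x_v]$ for all $v\in\Sigma$. This proves Theorem \ref{main}.

For Theorem \ref{sing}, suppose that $X$ has smooth points over every completion, and let smooth points $x_v$ be given for $v\in\Sigma$. We may enlarge $\Sigma$ so that it contains $\infty$ and all primes $p\leq293$. For each $v\in\Sigma$ choose a linear space $\Lambda_v$ over $\QQ_v$, of codimension $\sigma+1$, that meets $X$ transversally at $x_v$. Grassmannians satisfy weak approximation. By Bertini's theorem we can therefore find a linear space $\Lambda$ over $\QQ$, close to every $\Lambda_v$, that avoids the singular locus of $X$ and for which $X\cap\Lambda$ is a non-singular complete intersection.

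By the implicit function theorem, $X\cap\Lambda$ has a $\QQ_v$-point close to $x_v$ for each $v\in\Sigma$. It is cut out by a cubic and a quadratic form in $n-\sigma-1\geq17$ variables. By Zahid's theorem \cite{zahid} it therefore has $p$-adic points for all $p\notin\Sigma$. Theorem \ref{main} now provides a rational point of $X\cap\Lambda$ close to all the $x_v$, and this proves Theorem \ref{sing}.

\end{document}
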